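\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsfonts}
\newcommand{\R}{\mathbb R}
\newcommand{\cN}{{\cal N}}
\newcommand{\cE}{{\cal E}}
\newcommand{\cM}{{\cal M}}
\newcommand{\cF}{{\cal F}}
\newcommand{\tr}{\mathop{\rm tr}}
\newcommand{\Tr}{\mathop{\rm Tr}}
\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\centerline{\bf Darboux Transformation, Plancherel Formula and Completeness}
\centerline{\bf of Solitons for the Cylindrically Symmetric Chiral Field}
\vskip0.6cm

\begin{quote}\small
The cylindrically symmetric chiral field with values in $U(n)$ or in $S^2$ is solved in terms of its values $G(t)$ on the axis. The Darboux transformation multiplies $G$ by a rational factor, and the $N$-soliton solutions are given by one matrix formula without singularities. The energy of an arbitrary solution is expressed by a Fredholm determinant built from $G$. The passage from Cauchy data to $G$ is a homeomorphism of the whole energy space onto an explicit open set of $\dot H^{1/2}$ maps, and it turns the evolution into translation. As consequences, the $N$-soliton solutions are dense among all solutions of finite energy, and local energy decay holds with an explicit constant for data of any size.
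\end{quote}
\vskip0.6cm

{\bf 1.} The integrability of a nonlinear equation can be used in two ways. Dressing, B\"acklund and Darboux transformations produce particular solutions by algebra. The inverse scattering transform aims at all solutions, and it is complete only when its range and its Plancherel formula are known.

For the cylindrically symmetric chiral field the first way is well developed. The dressing method of Belinskii and Zakharov [1] was adapted to this model by Mikhailov and Yaremchuk [2]. Gutshabash [3] proposed a Darboux transformation (DT) and wrote formal $N$-soliton solutions as ordered exponentials. Dimakis, Kanning and M\"uller-Hoissen [4] obtained closed matrix formulas from a Sylvester equation, whose solution is assumed to be invertible.

The second way has been studied mainly for the noncompact targets of gravitation. There solutions come from the factorization of a monodromy matrix [5, 6]. This matrix is the value of the field on the axis, and it can be computed from initial data (see [7]). The conformal factor is the corresponding $\tau$-function [6, 8, 9]. In the stationary problem the factorization can fail along curves [10].

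For compact targets the general results come from analysis. Global regularity is due to Christodoulou and Tahvildar-Zadeh [11] and Struwe [12], and scattering for general targets to Nahas [13]. For spheres, Chiodaroli, Krieger and L\"uhrmann [14] bounded a scattering norm by a non-explicit function of the energy.

Our aim is to complete the second way for the targets $U(n)$ and $S^2$, and to show that the solitons of the first way approximate every solution of finite energy. The main results are statements (C) and (D) below. They say that the energy of a solution with axis value $G$ is
$$
E=-\ln\det(1-K_G^*K_G),\qquad K_G(x,y)=\frac1{2\pi}\,\frac{G(x)-G(y)}{x-y},
$$
and that the data of finite energy correspond homeomorphically to all those $G$ for which this expression is finite. No smallness, genericity or additional decay is assumed. On the way we show that the factorization never fails (A), and we replace the formal solutions of [3] by explicit regular ones (B). We have not found (C), (D) or the estimates (22) in the literature. The ingredients taken from [1, 2, 5--9] are derived again in the form we need.

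\medskip
{\bf 2.} The equation of the model is
$$
(rU)_t=(rV)_r,\qquad U=g_tg^{-1},\quad V=g_rg^{-1}. \eqno(1)
$$
The field $g$ takes values in $\cN$, which is either $U(n)$ or the sphere considered in [3],
$$
S^2=\{g_1\sigma_1+g_2\sigma_2+g_3\sigma_3:\ {\bf g}\in\R^3,\ {\bf g}^2=1\}\subset U(2).
$$
In both cases (1) describes radial wave maps $\R^{1+2}\to\cN$. A solution is called {\it regular} if it is smooth on all of $\R^{1+2}$. Equivalently, it is a smooth function of $(t,r)\in\R^2$ that is even in $r$. Its {\it axis value} is $G(t)=g(t,0)$.

For matrices we put $|M|^2=\tr M^*M$. For operators, $\|\cdot\|$ is the operator norm and $\|\cdot\|_2$ is the Hilbert--Schmidt norm. The energy in a disc and the total energy are
$$
E(t,r)=\frac12\int_0^r\big(|U|^2+|V|^2\big)(t,r')\,r'dr',\qquad E=E(0,\infty)\le\infty. \eqno(2)
$$
For $S^2$ the Hamiltonian of [3] is $E/2$.

We begin with the linear version of (1). For any smooth bounded matrix function $G$ put
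$$
w=t+\frac r2\Big(z+\frac1z\Big),\qquad a(z)=G(w)=\sum_k a_kz^k,\qquad |z|=1. \eqno(3)
$$
Then $a_k=a_{-k}$, and $\phi=a_0$ is the radial free wave with axis value $G$. The coefficients of $b=G'(w)$ satisfy $ka_k=\frac r2(b_{k-1}-b_{k+1})$ and $\partial_ra_k=\frac12(b_{k-1}+b_{k+1})$. Hence $\partial_r\sum_{k\ge1}k|a_k|^2$ telescopes to $\frac r2(|b_0|^2+|b_1|^2)=\frac r2(|\phi_t|^2+|\phi_r|^2)$. So the energy of $\phi$ in the disc is
$$
E_0(t,r)=\sum_{k\ge1}k|a_k|^2=\frac1{8\pi^2}\oint\!\!\oint\frac{|a(z)-a(z')|^2}{|z-z'|^2}\,|dz|\,|dz'|. \eqno(4)
$$
Let $K_G$ be the integral operator on $L^2(\R;\mathbb C^n)$ with the kernel written in Section 1. Its Hilbert--Schmidt norm is the $\dot H^{1/2}$ seminorm of $G$:
$$
[G]^2=\|K_G\|_2^2=\frac1{4\pi^2}\iint\frac{|G(x)-G(y)|^2}{(x-y)^2}\,dx\,dy. \eqno(5)
$$
If $[G]<\infty$, then
$$
\begin{gathered}
E_0(t,r)\le[G]^2,\qquad \int_\R E_0(t,r)\,dt\le\frac{\pi r}{\sqrt2}\,[G]^2,\\
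\lim_{u\to\infty}\ \sup_{0\le r\le|t|-u}E_0(t,r)=0.
\end{gathered} \eqno(6)
$$
Indeed, for $G\in C_0^\infty$ we have, in terms of Bessel functions,
$$
a_k=\frac{i^k}{2\pi}\int\hat G(\omega)J_k(\omega r)e^{i\omega t}d\omega,\qquad
[G]^2=\frac1{4\pi^2}\int|\omega|\,|\hat G|^2d\omega .
$$
By the Plancherel theorem for the Hankel transform, the total energy of $\phi$ is $[G]^2$. This gives the first inequality. The second follows from the Plancherel theorem in $t$ and the bound
$$
\sum_{k\ge1}kJ_k(x)^2\le\Big(\sum_{k\ge1}J_k^2\Big)^{1/2}\Big(\sum_{k\ge1}k^2J_k^2\Big)^{1/2}\le\frac{|x|}{\sqrt8}.
$$
A general $G$ is a limit of functions $G_j\in C_0^\infty$ in the seminorm (5). After adding constants and passing to a subsequence, they also converge almost everywhere. Both inequalities then extend by Fatou's lemma applied to (4). Finally, $E_0^{1/2}$ is a seminorm in $G$, and it vanishes on $G_j$ for $r\le|t|-u$ when $u$ is large. In that region $E_0\le[G-G_j]^2$, which proves the third relation.

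Returning to (1), we note that {\it a regular solution is determined by its axis value}. Equation (1) reads
$$
g_{tt}-g_{rr}-r^{-1}g_r=g_tg^{-1}g_t-g_rg^{-1}g_r .
$$
Let $v$ be the difference of two solutions with the same $G$. Fix $r_0>0$ and put $e(r)=\int_{|t|\le r_0-r}(|v|^2+|v_t|^2+|v_r|^2)\,dt$. In $e'(r)$ the boundary terms have a nonpositive sum, and the term $r^{-1}v_r$ contributes $-2r^{-1}\int|v_r|^2dt$. Therefore $e'\le{\rm const}\cdot e$. Since $e(0)=0$, we get $v=0$.

\medskip
{\bf 3.} We now construct the associated linear system from an arbitrary smooth $G:\R\to U(n)$. Let $P$ be the projector of $L^2(S^1;\mathbb C^n)$ onto the Hardy space $H^2$, spanned by the powers $z^k$, $k\ge0$. For a matrix loop $b$ let $T(b)=PbP$ on $H^2$, and put $T=T(a)$.

We use the following classical facts [15]. For a smooth invertible loop $a$ the operator $T(a)$ is Fredholm, and its index is minus the winding number of $\det a$. If $T(a)$ is invertible, there is a unique factorization
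$$
a=X\Psi,\qquad X=I+Yz^{-1}+O(z^{-2}), \eqno(7)
$$
with $\Psi^{\pm1}$ holomorphic for $|z|<1$ and $X^{\pm1}$ holomorphic for $|z|>1$. The factors are smooth up to the circle and depend smoothly on parameters.

In our case {\it $T$ is invertible for all $t$ and $r$}. The proof is a reflection argument of the kind used in [16]. The index is zero, because $a$ becomes constant as $r\to0$. Suppose $Tf=0$, so that $h=af$ contains only negative powers of $z$. Since $a(\bar z)=a(z)$ is unitary, on the circle we have
$$
h(\bar z)^*h(z)=f(\bar z)^*f(z).
$$
Both sides are integrable. The left side contains only negative powers and the right side only nonnegative ones, so both vanish. Thus the holomorphic function $f(\bar z)^*f(z)$ is zero in the disc. For real $z$ it equals $|f(z)|^2$, and hence $f=0$.

Define $g=\Psi|_{z=0}$. From $P(a\Psi^{-1})=PX=I$ we get $\Psi^{-1}=T^{-1}I$, where $T^{-1}$ acts on columns. With $\langle\cdot\rangle$ denoting the mean over the circle,
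$$
g^{-1}=\langle T^{-1}I\rangle,\qquad Y=\langle z\,a\,T^{-1}I\rangle. \eqno(8)
$$

The symmetries follow from the uniqueness of (7). The identity $a(z)=(a(\bar z)^*)^{-1}$ gives
$$
\Psi(\bar z)^*\Psi(z)=I, \eqno(9)
$$
so $g$ is unitary. The change $r\to-r$ is equivalent to $z\to-z$, so $g$ is even in $r$. At $r=0$ we have $g=G(t)$. If $G$ takes values in $S^2$, then $T=T^*$, and $g=g^*$ by (8). The continuous function $\tr g$ is then integer valued and vanishes on the axis. Hence $g\in S^2$.

The vector fields
$$
D_0=\partial_t-z\partial_r+\frac{z^2}r\partial_z,\qquad D_1=\partial_r-z\partial_t+\frac zr\partial_z
$$
annihilate $w$, and therefore $a$. Thus $(D_j\Psi)\Psi^{-1}=-X^{-1}D_jX$ on the circle. The left side is holomorphic inside, and the right side is holomorphic and bounded outside. So both are independent of $z$. Evaluating at $z=0$ and $z=\infty$, we find
$$
D_0\Psi=U\Psi,\qquad D_1\Psi=V\Psi,\qquad rU=(rY)_r,\qquad V=Y_t. \eqno(10)
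$$
The matrix $X^{-1}$ satisfies the same linear system as $\Psi$. The last two relations in (10) imply (1). Together with the uniqueness shown in Section 2, this proves the following.

\smallskip
{\bf (A)} {\it Every smooth $G:\R\to\cN$ is the axis value of exactly one regular solution. This solution takes values in $\cN$ and is given by (8) for all $t$ and $r$.}
\smallskip

The system (10) also gives $G$ in terms of the Cauchy data (compare [7] for null data). Fix a real $x\ne0$ and consider the curve $t=0$, $r=x\sin s$, $z=\tan(s/2)$, $0<s<\pi$. Along it
$$
\frac d{ds}=\frac x2\big[\sin s\;D_0+(1+\cos s)D_1\big].
$$
For $0\le s\le\pi/2$, let $F_+(s)$ be the value of $g^{-1}\Psi$ at the point $s$, and let $F_-(s)$ be the value of $X$ at the point $\pi-s$. By (10),
$$
\begin{gathered}
\partial_sF_+=g^{-1}mg\,F_+,\qquad \partial_sF_-=F_-m,\qquad F_\pm(0)=I,\\
m=\frac x2\big[\sin s\;U+(1-\cos s)V\big].
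\end{gathered} \eqno(11)
$$
Here $g,U,V$ are taken at $(0,x\sin s)$; $g$ and $U$ are even in $r$, and $V$ is odd. At $s=\pi/2$ we have $z=1$ and $w=x$, so (7) becomes
$$
G(x)=F_-(\pi/2)\,g(0,x)\,F_+(\pi/2). \eqno(12)
$$
Formulas (11), (12) and (8) solve the Cauchy problem by linear operations.

\medskip
{\bf 4.} In terms of $G$ the DT is a multiplication. Let $g$ be any regular solution, $\lambda$ a non-real number and $Q$ a constant orthogonal projector. Put
$$
\tilde G=G\chi,\qquad \chi(w)=I-Q+\frac{w-\lambda}{w-\bar\lambda}\,Q .
$$
For $r>0$ introduce
$$
\rho(\lambda)=(\lambda-t)\sqrt{1-\frac{r^2}{(\lambda-t)^2}},\qquad \zeta(\lambda)=\frac{\lambda-t-\rho(\lambda)}r, \eqno(13)
$$
with the principal branch of the root. Then $z=\zeta$ is the solution of $w=\lambda$ in the unit disc. Let $\Pi$ be the orthogonal projector onto the range of $\Psi(\bar\zeta)Q$, and put
$$
\tilde\Psi={\cal D}\,\Psi\,\chi(w),\qquad {\cal D}=I-\Pi+\frac{z-\bar\zeta}{z-\zeta}\,\Pi .
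$$
The residue of $\tilde\Psi$ at $\bar\zeta$ is proportional to $(I-\Pi)\Psi(\bar\zeta)Q=0$. The residue at $\zeta$ is proportional to $\Pi\Psi(\zeta)(I-Q)$, which vanishes by (9). In $\det\tilde\Psi$ the zeros and poles inside the disc cancel. Hence $\tilde G(w)=(X{\cal D}^{-1})\tilde\Psi$ is the factorization (7), and
$$
\tilde g=\Big(I-\Pi+\frac{\bar\zeta}{\zeta}\,\Pi\Big)g. \eqno(14)
$$
This is a dressing formula of the type found in [1, 2]. By (A), the solution $\tilde g$ is regular for every regular background $g$. Since $g\to g^{-1}$ is a symmetry of (1), we can also multiply $G$ by $\chi^{-1}$ on the left. The double step $G\to\chi^{-1}G\chi$ preserves the reduction to $S^2$.

A rational function that is unitary on $\R$ is a constant times a finite product of factors $\chi$. This is Potapov's theorem [17], applied after the poles in the upper half-plane are removed by a scalar Blaschke product. So the iterated transforms (14) of constant fields are exactly the regular solutions with rational $G$. We call them $N$-soliton solutions, where $N$ is the McMillan degree of $G$.

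They can be written without iteration. Take a minimal realization [18],
$$
G(w)=\big(I+C(w-A_1)^{-1}B\big)G_\infty,\qquad A_2=A_1-BC, \eqno(15)
$$
with constant matrices $A_1,B,C$ of sizes $N\times N$, $N\times n$, $n\times N$. The eigenvalues of $A_1$ and $A_2$ are the poles of $G$ and $G^{-1}$, so they are not real. Put $R_j=\rho(A_j)$, $Z_j=\zeta(A_j)$. Then $R_j=\frac r2(Z_j^{-1}-Z_j)$ is invertible, and
$$
\begin{gathered}
w-A_j=-\tfrac r2Z_j^{-1}(1-zZ_j)(1-z^{-1}Z_j),\\
(w-A_j)^{-1}=-R_j^{-1}\sum_kZ_j^{|k|}z^k .
\end{gathered} \eqno(16)
$$
Introduce also
$$
\begin{gathered}
L_1=\tfrac r2(Z_1^{-1}-Z_2)=\tfrac12(R_1+R_2+BC),\\
L_2=\tfrac r2(Z_2^{-1}-Z_1)=\tfrac12(R_1+R_2-BC).
\end{gathered}
$$

For any smooth unitary $G$ the operator $H=(1-P)aP$ is Hilbert--Schmidt, and $T^*T=1-H^*H$. Since $T$ is invertible,
$$
\tau(t,r)=\det T^*T>0 .
$$
We compute $\tau$ for (15). We may take $G_\infty=I$, so that $a^{-1}=I-C(w-A_2)^{-1}B$. By (16), the block of $T^*T-1$ with indices $j,k\ge0$ is
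$$
-\sum_{l\ge1}(a^{-1})_{j+l}\,a_{-l-k}=CZ_2^jR_2^{-1}\Big(\sum_{l\ge1}Z_2^lBCZ_1^l\Big)R_1^{-1}Z_1^kB .
$$
The matrix $W=\frac r2(Z_1^{-1}-Z_2^{-1})$ satisfies $W-Z_1WZ_2=W-Z_2WZ_1=A_1-A_2=BC$. Therefore
$$
\sum_{k\ge0}Z_1^kBCZ_2^k=W=R_1-L_2,\qquad \sum_{l\ge1}Z_2^lBCZ_1^l=Z_2WZ_1=R_1-L_1 .
$$
Using $\det(1+MM')=\det(1+M'M)$ and $R_1+R_2=L_1+L_2$, we obtain
$$
\tau=\det\big(1+R_2^{-1}(R_1-L_1)R_1^{-1}(R_1-L_2)\big)=\frac{\det L_1\,\det L_2}{\det R_1\,\det R_2}. \eqno(17)
$$
In particular, $L_1$ and $L_2$ are invertible.

Now put $f=I+C(1-zZ_2)^{-1}L_2^{-1}B$. From $aC=C(w-A_1)^{-1}(w-A_2)$ and (16),
$$
\begin{aligned}
af&=I+C(w-A_1)^{-1}\big[L_2+\tfrac r2(z^{-1}-Z_2^{-1})\big]L_2^{-1}B\\
&=I-CZ_1(z-Z_1)^{-1}L_2^{-1}B .
\end{aligned}
$$
The last term contains only negative powers of $z$, so $Tf=I$. By (8), $g^{-1}=I+CL_2^{-1}B$, and hence $g=I-CL_1^{-1}B$. We have proved the following.

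\smallskip
{\bf (B)} {\it The $N$-soliton solution with axis value (15) is
$$
g=\big(I-2C\,(R_1+R_2+BC)^{-1}B\big)G_\infty,\qquad R_j=\sqrt{(A_j-t)^2-r^2}, \eqno(18)
$$
with the branch (13). The inverse exists for all $t$ and $r$, and $g$ takes values in $S^2$ whenever $G$ does.}
\smallskip

Formula (18) has the structure of the solutions in [4], but here the invertibility is proved. Multiple poles and common eigenvalues of $A_1$ and $A_2$ are allowed. The latter always occur for $S^2$, where $G=G^{-1}$.

For example, take $A_{1,2}=i(\sigma_3\cos\vartheta\pm\sigma_1\sin\vartheta)$, $C=I$, $G_\infty=\sigma_3$, with $0<\vartheta\le\pi/2$. Then $G=(w-A_1)^{-1}\sigma_3(w-A_1)$ runs once around a circle of angular radius $\vartheta$ on $S^2$. Writing $\rho(i)=p+iq$, we get $L_{1,2}=p+iq\sigma_3\cos\vartheta\pm i\sigma_1\sin\vartheta$ and
$$
\frac{g_1+ig_2}{1+g_3}=\frac{\sin\vartheta}{q\cos\vartheta+ip},\qquad
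\tau=\Big(\frac{p^2+q^2\cos^2\vartheta+\sin^2\vartheta}{p^2+q^2}\Big)^2. \eqno(19)
$$

\medskip
{\bf 5.} We turn to the Hamiltonian. First we show that for every regular solution
$$
E(t,r)=-\ln\tau(t,r). \eqno(20)
$$
This is the compact counterpart of the relation between the conformal factor and the $\tau$-function [6, 8, 9]. The determinant is differentiated as in Widom's work [19].

By (7), $T^{-1}=T(\Psi^{-1})T(X^{-1})$. Hence
$$
T_rT^{-1}=T(a_r\Psi^{-1})T(X^{-1})=T(a_ra^{-1})-\Omega,
$$
where $\Omega=Pa_r\Psi^{-1}(1-P)X^{-1}P$ is of trace class. The matrix $a_ra^{-1}$ is anti-Hermitian, so
$$
\partial_r\ln\tau=\Tr\big(T_rT^{-1}+(T_rT^{-1})^*\big)=-2\,{\rm Re}\Tr\Omega .
$$
The general formula $\Tr Pb(1-P)cP=\sum_{k\ge1}k\tr b_kc_{-k}$ gives
$$
\Tr\Omega=\big\langle\tr\,(X^{-1}a_r\Psi^{-1})(zX^{-1}X_z)\big\rangle .
$$
Put $\beta=X^{-1}G'(w)\Psi^{-1}=\sum\beta_kz^k$. Differentiating (7) in $t$, $r$ and $z$, we find
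$$
\begin{gathered}
\beta=X^{-1}X_t+\Psi_t\Psi^{-1},\qquad
\tfrac12(z+z^{-1})\beta=X^{-1}X_r+\Psi_r\Psi^{-1},\\
\tfrac r2(z-z^{-1})\beta=zX^{-1}X_z+z\Psi_z\Psi^{-1}.
\end{gathered}
$$
The constant terms give $\beta_0=U$ and $\beta_1=\beta_{-1}=V$. The negative powers in the third relation give $zX^{-1}X_z$. Thus
$$
\Tr\Omega=\frac r4\sum_{k\ge1}\tr\,(\beta_{k-1}+\beta_{k+1})(\beta_{-k-1}-\beta_{1-k}).
$$
The products whose indices add up to zero telescope to $-\tr(\beta_0^2+\beta_1\beta_{-1})=|U|^2+|V|^2$. The other products add up to
$$
\tfrac12\big[(\tr\beta^2)_{-2}-\tr\beta_{-1}^2\big]-\tfrac12\big[(\tr\beta^2)_{2}-\tr\beta_1^2\big].
$$
This is zero, because $\tr\beta^2=\tr(G'G^{-1})^2(w)$ is invariant under $z\to1/z$. So $\partial_r\ln\tau=-\frac r2(|U|^2+|V|^2)$. Since $\tau(t,0)=1$, (20) follows.

Write the eigenvalues of $H^*H$ as $1-e^{-\varepsilon_j}$. Then $\sum\varepsilon_j=E(t,r)$ by (20), while $\sum(1-e^{-\varepsilon_j})=\|H\|_2^2=E_0(t,r)$ by (4). Since $\varepsilon/(1+\varepsilon)\le1-e^{-\varepsilon}\le\varepsilon$, we obtain
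$$
E_0(t,r)\le E(t,r)\le\big(1+E(t,r)\big)E_0(t,r),\qquad \|T^{-1}\|^2\le e^{E(t,r)}. \eqno(21)
$$

To pass to the limit $r\to\infty$, we transfer $H$ from the circle to the interval $(t-r,t+r)$. Write $z=e^{i\theta}$, $|\theta|<\pi$, and multiply all functions by $e^{i\theta/2}$. Then $2P-1$ multiplies $e^{i\kappa\theta}$, $\kappa\in\mathbb Z+\frac12$, by the sign of $\kappa$. It exchanges even and odd functions of $\theta$, whereas $a$ preserves both classes. Identify each class with $L^2(0,\pi)$. The two off-diagonal blocks of $2P-1$ are then $iS$ and $-iS^*$, where $S$ is the unitary operator $\cos\kappa\theta\mapsto\sin\kappa\theta$, $\kappa>0$. Its principal value kernel is
$$
\frac2\pi\sum_{\kappa>0}\sin\kappa\theta\cos\kappa\theta'=\frac2\pi\,\frac{\sin(\theta/2)\cos(\theta'/2)}{\cos\theta'-\cos\theta}.
$$
Accordingly, the blocks of $[P,a]$ are $iK_{t,r}$ and $iS^*K_{t,r}S^*$, where $K_{t,r}=\frac12[S,a]$. In the decomposition defined by $P$, the blocks of the same commutator are $-H$ and $Pa(1-P)$. Up to sign, both are the Hankel matrix $(a_{j+k+1})$. Hence $K_{t,r}$ and $H$ have the same singular values, and
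$$
\|K_{t,r}\|_2^2=E_0(t,r),\qquad \det(1-K_{t,r}^*K_{t,r})=e^{-E(t,r)}.
$$
After the unitary change of variable $x=t+r\cos\theta$, the kernel of $K_{t,r}$ becomes
$$
K_{t,r}(x,y)=\frac{\nu(x)}{\nu(y)}\,K_G(x,y),\qquad \nu(x)=\Big(\frac{t+r-x}{x-t+r}\Big)^{1/4}.
$$
We extend it by zero to $\R^2$. As $r\to\infty$ it tends to $K_G(x,y)$ pointwise.

If $[G]=\infty$, Fatou's lemma and (21) give $E(t,\infty)=\infty$. If $[G]<\infty$, then $\|K_{t,r}\|_2\le\|K_G\|_2$ by (6). Together with pointwise convergence, this implies $\|K_{t,r}-K_G\|_2\to0$. The determinants therefore converge.

For any measurable unitary $G$, the operator $K_G$ is half the commutator of $G$ with the Hilbert transform, so $\|K_G\|\le1$. Put
$$
\cF(G)=\sum_{k\ge1}\frac1k\Tr\,(K_G^*K_G)^k\in[0,\infty].
$$
When $[G]<\infty$, this equals $-\ln\det(1-K_G^*K_G)$. We arrive at the Plancherel formula of the model.

\smallskip
{\bf (C)} {\it For every regular solution and every $t$, $E(t,\infty)=\cF(G)$. The energy is finite if and only if $[G]<\infty$ and $\|K_G\|<1$. In that case $[G]^2\le E$, and
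$$
\begin{gathered}
E_0(t,r)\le E(t,r)\le(1+E)\,E_0(t,r),\\
\sup_{r>0}\frac1r\int_\R E(t,r)\,dt\le\frac\pi{\sqrt2}\,E(1+E),\qquad
\lim_{u\to\infty}\ \sup_{0\le r\le|t|-u}E(t,r)=0.
\end{gathered} \eqno(22)
$$}

The relations (22) follow from (21) and (6). Thus in every disc and at every time the energy is comparable with that of one fixed free wave. The integral bound concerns one local energy norm and not the full scattering norm of [14], but its dependence on $E$ is explicit.

Let $T_G$ be the Toeplitz operator with symbol $G$ on the Hardy space of the half-plane. The nonzero eigenvalues of $K_G^*K_G$ are those of $1-T_G^*T_G$ together with those of $1-T_GT_G^*$. So the condition $\|K_G\|<1$ means that $T_G$ is invertible. For $S^2$ the Hamiltonian of [3] equals $-\ln\det T_G^2$. Determinants of this kind were studied for $H^{1/2}$ loops in [20].

For the solitons (18) we have $R_j/(ir)\to\Sigma_j$ as $r\to\infty$. Here $\Sigma_j$ equals $\pm1$ on the spectral subspaces of $A_j$ belonging to the upper and lower half-planes. If $\Sigma_1+\Sigma_2$ is invertible, it intertwines $\Sigma_1$ and $\Sigma_2$, so that $\det\Sigma_1\det\Sigma_2=1$. Hence (17) and (20) give
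$$
e^{-E}=\Big(\det\frac{\Sigma_1+\Sigma_2}2\Big)^2. \eqno(23)
$$
For the example (19), $E=-4\ln\cos\vartheta$, whereas $[G]^2=2\sin^2\vartheta$. The value $\vartheta=\pi/2$ shows that the condition $\|K_G\|<1$ cannot be dropped. The limit $\vartheta\to\pi/2$ shows that the factor $1+E$ in the first line of (22) has the right order of growth.

\medskip
{\bf 6.} We now extend the correspondence to the whole energy space. Let $\cE$ consist of the pairs $d=(g,g_t)$ of functions of $r>0$ such that $g$ is locally absolutely continuous with values in $\cN$, $g_t$ is tangent to $\cN$ at $g$, and $g_r,g_t\in L^2(r\,dr)$. Let
$$
\cM=\{G:\R\to\cN\ \hbox{measurable}:\ [G]<\infty,\ \|K_G\|<1\}.
$$
The distances in these spaces are
$$
|g(1)-\tilde g(1)|+\|(g_r-\tilde g_r,\;g_t-\tilde g_t)\|_{L^2(r\,dr)},\qquad
\|G-\tilde G\|_{L^2(0,1)}+[G-\tilde G].
$$
The set $\cM$ is open among the maps with $[G]<\infty$, and $\cF$ is continuous on it. As for the nonlinear Fourier transform [21], we shall combine weak continuity with the Plancherel formula.

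We say that $d_j\to d$ {\it weakly} if the maps $g_j$ converge locally uniformly in $r>0$ and their derivatives in $r$ and $t$ converge weakly in $L^2(r\,dr)$. A sequence of bounded energy has a weakly convergent subsequence. The energy is weakly lower semicontinuous, and weak convergence together with $E(d_j)\to E(d)$ implies convergence in $\cE$.

We say that $G_j\to G$ {\it weakly} if $G_j\to G$ in $L^2_{\rm loc}$ and $\cF(G_j)$ is bounded. Then $K_{G_j}\to K_G$ weakly in the Hilbert--Schmidt class. Each term of the series for $\cF$ is a power of a Schatten norm, so it is lower semicontinuous. Hence $\cF(G)\le\liminf\cF(G_j)$. If $\cF(G_j)\to\cF(G)$, the first term $\|K_{G_j}\|_2^2$ must converge separately, and then $G_j\to G$ in $\cM$.

We need two dense sets. The first consists of smooth data that are constant, with $g_t=0$, near $r=0$ and $r=\infty$. To approximate $d\in\cE$, make $g$ constant and $g_t$ zero on each side of $[\epsilon,1/\epsilon]$, mollify in $r$, and project onto $\cN$ and its tangent spaces. By Struwe's theorem [12], smooth radial data of finite energy with values in a compact manifold without boundary generate a global smooth wave map. So these are data of regular solutions.

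The second is the set of rational maps in $\cM$. The substitution $x\to(x-i)/(x+i)$ turns (5) into the $H^{1/2}$ seminorm on the circle, and smooth loops are dense in $H^{1/2}(S^1;\cN)$ [22]. It remains to approximate a smooth loop by rational ones in $C^1$. A smooth loop in $S^2$ omits a point, and we approximate its stereographic coordinate by trigonometric polynomials; this case is contained in [23]. A smooth loop in $U(n)$ is homotopic to ${\rm diag}(z^k,1,\dots,1)$. So it is the product of this loop and finitely many smooth loops close to $I$. Each of these is the Cayley transform of an anti-Hermitian loop, which we approximate by anti-Hermitian trigonometric polynomials.

Define $\Phi(d)=G$ by (11), (12) for any $d\in\cE$. Since $1-\cos s\le\sin s$ on $[0,\pi/2]$, we have $|m|\le\frac r2(|U|+|V|)$ at $r=|x|\sin s$. Thus for each $s$
$$
\int_\R|m|^2\,\frac{dx}{|x|}\le2E(d). \eqno(24)
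$$
By Minkowski's inequality, $m$ is integrable in $s$ for almost every $x$, so $\Phi(d)$ is well defined.

The solutions $F_\pm$ are unitary. Therefore, by (24), replacing $m$ by zero outside $[\epsilon,\pi/2-\epsilon]$ changes $\Phi(d)$ by at most ${\rm const}\cdot\epsilon\sqrt{E(d)}$ in $L^2(dx/|x|)$. Let $d_j\to d$ weakly and fix $x\ne0$. On the shortened interval the coefficients in (11) converge weakly in $L^2(ds)$. The solutions are then equicontinuous, and every uniform limit satisfies the limiting integral equation. So they converge uniformly. By dominated convergence in $x$, and then letting $\epsilon\to0$, we obtain
$$
d_j\to d\ \hbox{weakly}\quad\Longrightarrow\quad\Phi(d_j)\to\Phi(d)\ \hbox{in }L^2_{\rm loc}. \eqno(25)
$$
Approximating $d$ by data from the first dense set and using (C), we see that $\Phi(d)\in\cM$ and
$$
\cF(\Phi(d))\le E(d). \eqno(26)
$$

To construct the inverse, let smooth maps $G_j$ converge weakly to $G$. Let $d_j$ be the data at $t=0$ of the regular solutions given by (A). Their energies are bounded, by (C). Fix $r>0$. The loops $G_j(w)$ are unitary and converge in measure, so their Toeplitz operators satisfy $T_j\to T$ and $T_j^*\to T^*$ strongly. By (21) the norms $\|T_j^{-1}\|$ are bounded. Hence $T$ and $T^*$ are bounded below, $T$ is invertible, and $T_j^{-1}\to T^{-1}$ strongly.

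By (8) and (10), the quantities $g_j(r)$ and $rY_j(r)=\int_0^rU_j\,r'dr'$ therefore tend to limits that depend only on $G$. These limits determine every weak limit point of $d_j$. So $d_j$ converges weakly to an element $\Xi(G)\in\cE$ that does not depend on the sequence. For any $G\in\cM$ we may choose rational $G_j$ converging to $G$ in $\cM$, and this gives
$$
E(\Xi(G))\le\cF(G). \eqno(27)
$$

By (25), $\Phi(\Xi(G))=G$. Conversely, if data $d_j$ from the first dense set converge to $d$, then $\Phi(d_j)\to\Phi(d)$ weakly, so $\Xi(\Phi(d))=d$. Thus $\Phi$ is a bijection, and (26), (27) are equalities.

If $d_j\to d$ in $\cE$, then $\Phi(d_j)\to\Phi(d)$ weakly and the values of $\cF$ converge. Hence $\Phi$ is continuous. If $G_j\to G$ in $\cM$, every weak limit point of $\Phi^{-1}(G_j)$ equals $\Phi^{-1}(G)$ by (25), and the energies converge. Hence $\Phi^{-1}$ is continuous. Finally, the data of a regular solution at time $t$ correspond to $G(\cdot+t)$, and translation is jointly continuous on $\R\times\cM$. This proves our main statement.

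\smallskip
{\bf (D)} {\it For $\cN=U(n)$ and $\cN=S^2$, the map $\Phi$ defined by (11), (12) is a homeomorphism of $\cE$ onto $\cM$, and
$$
E(d)=-\ln\det(1-K_G^*K_G),\qquad G=\Phi(d).
$$
The evolution (1) extends uniquely to a continuous flow on $\cE$, which $\Phi$ carries into the translations $G\to G(\cdot+t)$. Every trajectory of this flow is the limit in $\cE$, uniformly on bounded time intervals, of $N$-soliton solutions (18) of finite energy with values in $\cN$.}
\smallskip

For a regular solution of finite energy, the same solitons approximate the distribution of energy for all times at once. Indeed, $H$ is linear in $G$, so (6) gives $\|H_j-H\|_2\le[G_j-G]$ for all $t$ and $r$. Hence $\tau_j\to\tau$ uniformly. Since $\tau\ge e^{-E}$, (20) gives $\sup_{t,r}|E_j(t,r)-E(t,r)|\to0$.

\medskip
{\bf 7.} We close with three remarks. A real M\"obius change of the variable in $G$ preserves the singular values of $K_G$. By (D), time translations and dilations therefore extend to an action of $PSL(2,\R)$ on $\cE$ that preserves the energy.

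The equation of sine-Gordon type in [3] is derived under the normalization ${\bf g}_\xi^2={\bf g}_\eta^2=1$, where $\xi,\eta=(t\mp r)/2$. But (1) implies $\partial_\eta({\bf g}_\xi^2)=-r^{-1}({\bf g}_\xi^2-{\bf g}_\xi{\bf g}_\eta)$, so this normalization forces ${\bf g}_r=0$. For this reason we have not used that equation, and we make no claim about its integrability.

Unitarity entered in the invertibility of $T$ and in the bounds (21), (26). The noncompact targets of the Ernst equation would need a different form of these arguments, and they are not treated here.

\vskip1.2cm
\centerline{\bf References}
\vskip0.4cm
{\parindent0pt\parskip0.2cm

[1]. Belinskii V.A. and Zakharov V.E. Sov. Phys. JETP {\bf 48}, 985 (1978).

[2]. Mikhailov A.V. and Yaremchuk A.I. Nucl. Phys. {\bf B202}, 508 (1982).

[3]. Gutshabash E.Sh. Darboux Transformation and Exact Solutions in the model of Cylindrically Symmetrical Chiral Field, arXiv:nlin/0012066.

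[4]. Dimakis A., Kanning N. and M\"uller-Hoissen F. SIGMA {\bf 7}, 118 (2011); arXiv:1106.4122.

[5]. Ward R.S. Gen. Rel. Grav. {\bf 15}, 105 (1983); Woodhouse N.M.J. Class. Quantum Grav. {\bf 6}, 933 (1989).

[6]. Breitenlohner P. and Maison D. Ann. Inst. H. Poincar\'e Phys. Th\'eor. {\bf 46}, 215 (1987).

[7]. Fuchs A. and Reisenberger M.P. Integrable structures and the quantization of free null initial data for gravity, arXiv:1704.06992.

[8]. Korotkin D. and Nicolai H. Phys. Rev. Lett. {\bf 74}, 1272 (1995); arXiv:hep-th/9412072.

[9]. Mason L.J., Singer M.A. and Woodhouse N.M.J. Tau-functions, twistor theory, and quantum field theory, arXiv:math-ph/0105038.

[10]. C\^amara M.C. and Cardoso G.L. Riemann--Hilbert problems, Toeplitz operators and ergosurfaces, arXiv:2404.03373; see also their review arXiv:2603.16847.

[11]. Christodoulou D. and Tahvildar-Zadeh A.S. Comm. Pure Appl. Math. {\bf 46}, 1041 (1993).

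[12]. Struwe M. Math. Z. {\bf 242}, 407 (2002); Calc. Var. Partial Differential Equations {\bf 16}, 431 (2003).

[13]. Nahas J. Scattering of wave maps from $\R^{2+1}$ to general targets, arXiv:1012.0336.

[14]. Chiodaroli E., Krieger J. and L\"uhrmann J. Concentration compactness for critical radial wave maps, arXiv:1611.08557.

[15]. Clancey K. and Gohberg I. Factorization of Matrix Functions and Singular Integral Operators (1981), Birkh\"auser; Pressley A. and Segal G. Loop Groups (1986), Oxford University Press, Chapter 8.

[16]. Zhou X. SIAM J. Math. Anal. {\bf 20}, 966 (1989).

[17]. Potapov V.P. Amer. Math. Soc. Transl. (2) {\bf 15}, 131 (1960).

[18]. Bart H., Gohberg I. and Kaashoek M.A. Minimal Factorization of Matrix and Operator Functions (1979), Birkh\"auser.

[19]. Widom H. Adv. Math. {\bf 13}, 284 (1974); {\bf 21}, 1 (1976).

[20]. Pickrell D. Loops in $SU(2)$ and factorization, arXiv:0903.4983; Basor E. and Pickrell D. Loops in $SU(2)$ and factorization, II, arXiv:2009.14267.

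[21]. Tao T. and Thiele C. Nonlinear Fourier Analysis, arXiv:1201.5129.

[22]. Brezis H. and Nirenberg L. Selecta Math. (N.S.) {\bf 1}, 197 (1995).

[23]. G\'erard P. and Lenzmann E. Global well-posedness and soliton resolution for the half-wave maps equation with rational data, arXiv:2412.03351.

}
\end{document}
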